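\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\sF}{\mathscr F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\bH}{\mathbf H}
\newcommand{\bh}{\mathbf h}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\As}{As}
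\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frob}{Frob}

\title[Control theorems over the Hecke algebra]{Control Theorems over the Hecke Algebra for Hilbert Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ordinary middle degree cohomology of a Hida tower of Hilbert modular varieties is free over the Hecke algebra, after localizing at a non-Eisenstein maximal ideal whose residual representation is not scalar at any prime above $p$. As a Galois module it is the Asai representation of the family. The Hecke algebra is Gorenstein and satisfies exact control, and mod $p$ multiplicity one holds in every weight. The prime $p$ is odd and the tame level need not be minimal; one dihedral case is excluded when every prime above $p$ is ramified. This strengthens a theorem of Sheth, which gives freeness over the Iwasawa algebra.
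\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be an odd prime. By work of Hida and Ohta \cite{Oht99}, the anti-ordinary part of
$$\varprojlim_r H^1_{\textrm{\'et}}(Y_1(Np^r)_{\overline\Q},\Z_p),\qquad p\nmid N,$$
is free over the Iwasawa algebra and specializes to the cohomology in each weight and level. Many applications need the finer structure of this module over the Hecke algebra, which is described by the following theorem \cite{MW86}, \cite[\S2.1]{Wil95}.

\begin{thm}[Mazur--Wiles, Wiles]\label{MW}
Let $\m$ be a maximal ideal of Hida's Hecke algebra such that $\overline\rho_\m$ is irreducible and its two characters at $p$ are distinct. Then the localization at $\m$ of the above module is free of rank two over the localized Hecke algebra, and this algebra is Gorenstein.
\end{thm}

Sheth \cite{She24} extended Ohta's theorem to Hilbert modular varieties. He proved freeness over the Iwasawa algebra and exact control in self-dual weights, when $p$ is unramified and $\overline\rho_\m$ has non-solvable image. Our aim is to upgrade his theorem to an analogue of Theorem \ref{MW}.

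\subsection{Main results}
Let $F$ be totally real of degree $g$, let $G=\mathrm{Res}_{F/\Q}\GL_2$, and put $\cO_p=\cO_F\otimes\Z_p$. We allow $p$ to ramify in $F$. Let $\mathfrak N$ be an ideal prime to $p$, and let $U^{(p)}$ be the tame level group of matrices congruent to $\smat{*}{*}{0}{1}$ modulo $\mathfrak N$. Fix a closed subgroup $D\subseteq\cO_p^\times$ containing the global units congruent to $1$ modulo $\mathfrak N$. For $n\ge1$ put
$$U_{n,p}=\left\{\gamma\in\GL_2(\cO_p):\gamma\equiv\smat{x}{*}{0}{x}\bmod p^n\text{ for some }x\in D\right\}.$$
Let $U_{0,p}$ consist of the matrices that are upper triangular modulo $p$, and put $U_n=U^{(p)}U_{n,p}$. We assume that $U_0$ is sufficiently small in the sense of \cite{She24}: its arithmetic groups, modulo their centres, act freely on $\mathcal H^g$. We write $Y_G(U_n)$ for the Hilbert modular variety over $\overline\Q$.

Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with residue field $k$. Let $\fS_n$ be the group of diagonal matrices in $U_{n,p}$ modulo $D$, and put $\Lambda_n=\cO[[\fS_n]]$. A \emph{weight} is a dominant algebraic character $\lambda$ of the diagonal torus that is trivial on $D$. It defines an $\cO$-local system $V_\lambda$, and a module $\cO[-\lambda]$ on which $\fS_0$ acts by $\lambda^{-1}$. The choice $D=\cO_p^\times$ gives Sheth's tower and his self-dual weights. The smallest $D$ allows all weights.

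Let $e'$ be the anti-ordinary projector. Consider the $\Lambda_0$-algebra of endomorphisms of $e'\varprojlim_nH^g(Y_G(U_n),\cO)$ generated by $\mathcal T_v,\mathcal S_v$ for $v\nmid\mathfrak Np$ and by the transposes $\mathcal U'_v$ of the operators $\mathcal U_v$ for $v\mid\mathfrak Np$. Let $\m$ be a maximal ideal of this algebra, let $\bh$ be the localization, and put
$$\bH=e'\varprojlim_nH^g(Y_G(U_n),\cO)_\m .$$
The modules in \cite{She24} are localized only for the spherical Hecke algebra, so they are finite direct sums of these. We consider two hypotheses.

\begin{itemize}
\item[(H1)] There is an absolutely irreducible representation $\overline\rho$ of $G_F$ such that $\overline\rho(\Frob_v)$ has characteristic polynomial $X^2-\mathcal T_vX+N(v)\mathcal S_v$ modulo $\m$ for $v\nmid\mathfrak Np$. It is not induced from a CM subfield of $F(\zeta_p)$ in which all primes of $F$ above $p$ split.
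\item[(H2)] For every $\p\mid p$, the group $\overline\rho(G_{F_\p})$ does not consist of scalars.
\end{itemize}

Hypothesis (H1) holds if the image of $\overline\rho$ is not solvable. Its second sentence is automatic if some prime above $p$ is unramified over $\Q$. We enlarge $\cO$ so that $\bh/\m=k$ and $k$ contains the eigenvalues of all elements of $\overline\rho(G_F)$. Let $\rho:G_F\to\GL_2(\bh)$ be the representation of the Hida family, and let $\As(\rho)$ be its tensor induction to $G_\Q$.

\begin{thm}\label{main}
Assume \textup{(H1)} and \textup{(H2)}.
\begin{itemize}
\item[(a)] The module $\bH$ is free of rank $2^g$ over $\bh$, and $\bH\cong\As(\rho)$ as an $\bh[G_\Q]$-module.
\item[(b)] The ring $\bh$ is Gorenstein, and it is finite free over $\Lambda_n$ for all $n\ge1$.
\item[(c)] Let $n\ge0$, let $\lambda$ be a weight, and put $\bh_{n,\lambda}=\bh\otimes_{\Lambda_n}\cO[-\lambda]$. There are Hecke and Galois equivariant isomorphisms
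$$\As(\rho)\otimes_\bh\bh_{n,\lambda}\cong\bH\otimes_{\Lambda_n}\cO[-\lambda]\cong e'H^g(Y_G(U_n),V_\lambda)_\m .$$
In particular $\bh_{n,\lambda}$ is the Hecke algebra of the last module, which is free over it.
\end{itemize}
Under \textup{(H1)} alone, $\bH$ is still free over $\Lambda_n$ for $n\geq1$, the second isomorphism in \textup{(c)} holds, and $\bH\cong\As(\rho)\otimes_\bh M$ for some $\bh$-module $M$.
\end{thm}

The last sentence contains the main theorem of \cite{She24}. Hypothesis (H2) cannot be dropped from (a): for $F=\Q$, multiplicity one fails when $\overline\rho$ is unramified at $p$ with scalar Frobenius \cite{Wie07}. We do not prove such a converse for $g>1$.

\subsection{Arithmetic applications}
The first consequence is mod $p$ multiplicity one.

\begin{cor}\label{multone}
Assume \textup{(H1)} and \textup{(H2)}. For every $n\ge1$ and every weight $\lambda$, the $\m$-torsion in $e'H^g(Y_G(U_n),V_\lambda\otimes k)$ is isomorphic to $\As(\overline\rho)$.
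\end{cor}

In Sheth's setting the local hypothesis is often automatic.

\begin{cor}\label{odd}
Suppose that $D=\cO_p^\times$, that $p$ is unramified in $F$, and that $[F_\p:\Q_p]$ is odd for all $\p\mid p$. Then parts \textup{(a)--(c)} of Theorem \ref{main} hold for every non-Eisenstein $\m$.
\end{cor}

This covers a real quadratic field in which $p$ splits, a basic case for the Asai--Flach Euler system that motivates \cite{She24}.

\subsection{Comparison with other work}
The closest earlier result is due to Dimitrov \cite{Dim13}. He proves freeness over the Hecke algebra by patching, under a large image hypothesis and a Fontaine--Laffaille hypothesis. We need neither, and we use no modularity lifting theorem. As in the proof of Theorem \ref{MW}, we reduce to the fact that an eigenform is determined by its $q$-expansion.

The reduction has two parts. First we show that the Hodge--Tate map sends ordinary cohomology \emph{onto} the lattice of ordinary cusp forms; for modular curves compare \cite{Oht95}. For this we use the Bruhat stratification of the flag variety as in \cite{CGH20,CGJ23}, which treat unipotent level for groups split at $p$. We need Borel level and arbitrary $p$. The required local bound is suggested by geometric Sen theory (see \cite{He24}), and Lemma \ref{pdiv} was inspired by \cite{BCH25}. This argument also replaces the vanishing theorem of Caraiani--Tamiozzo \cite{CT23} used by Sheth.

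Second, we split off the factor $\As(\rho)$, as the plectic conjecture \cite{NS16} predicts, using Nekov\'a\v r's partial Frobenii \cite{Nek18}. Jiang--Pan \cite{JP26} obtain a rational decomposition of this kind for completed cohomology. They too identify partial operators by passing to very general weights.

\section{Background on Hilbert modular varieties}

In this section, we collect the known results that we use. Except where the operators at $\mathfrak N$ are involved, they also apply to smaller tame levels with the same centre. We put $C=\mathbb C_p$, and ``almost'' refers to the maximal ideal $\m_C$ of $\cO_C$.

\subsection{Hida theory}
For $m\ge\max(n,1)$, let $U_{n,m}\subseteq U_n$ consist of the elements that are upper triangular modulo $p^m$. All the groups $U_n$ contain the same global scalars, so $Y_G(U_m)\to Y_G(U_{n,m})$ is Galois with group $\fS_n/\fS_m$. Hida's lemmas on independence of level and weight (see \cite{Hid89a} and \cite[\S2.7]{LRZ}) turn descent along this cover into a spectral sequence
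\begin{equation}\label{tor}
\Tor_{-i}^{\cO[\fS_n/\fS_m]}\big(e'H^j(Y_G(U_m),\cO),R[-\lambda]\big)\Longrightarrow e'H^{i+j}(Y_G(U_n),V_\lambda\otimes R).
\end{equation}
Here $R$ is a quotient of $\cO/p^m$, or $R=\cO$ and $\lambda=0$.

Let $e=\lim\mathcal U_p^{r!}$ be the ordinary projector. It is adjoint to $e'$ under Poincar\'e duality, and conjugate to $e'$ under the Atkin--Lehner element at $p$. Pullback from level $U_n$ to level $U_{n,m}$ is an isomorphism on ordinary parts. After localizing at a non-Eisenstein ideal, $H^i_c$ and $H^i$ agree \cite[\S2.3]{CT23}.

\subsection{Galois representations}\label{galois}
Let $\T\subseteq\bh$ be the $\Lambda_0$-subalgebra generated by the operators away from $\mathfrak N$. It acts semisimply on cuspidal anti-ordinary cohomology in characteristic zero. By Corollary \ref{control} below it is therefore reduced, and under (H1) the representations $\rho_\pi$ of the eigenforms glue to a representation $\rho$ over $\T$. Frobenius elements are geometric. We normalize the canonical model so that (G2) holds; the other usual convention only twists $\rho$ by a character.

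\begin{itemize}
\item[(G1)] For $\p\mid p$ there are characters $\psi_\p,\psi'_\p:G_{F_\p}\to\T^\times$ such that each classical specialization of $\rho|_{G_{F_\p}}$ has a stable line with character $\psi_\p$ and quotient $\psi'_\p$. In weight $\lambda=0$, the characters $\psi_\p$ and $\psi'_\p\chi_{\rm cyc}$ have finite order on inertia. The ratios $\psi_\p/\psi'_\p$ correspond on inertia to the character
$$\kappa(u)=N(u)^{\pm1}[\diag(u,u^{-1})]^{\pm1}$$
of $\cO_p^\times$, where the signs depend only on conventions \cite{Wil88,Hid89b}.
\item[(G2)] For cuspidal $\pi$ of parallel weight two, the $\pi$-part of $H^g(Y_G(U_n),\overline\Q_p)$ is a sum of copies of $\As(\rho_\pi)$ \cite{BL84,Nek18}.
\item[(G3)] Let $\ell$ be totally split in $F$ and prime to $p$ and the level. The partial Frobenius endomorphisms in characteristic $\ell$ give commuting operators $\Phi_v$, for $v\mid\ell$, on $H^g(Y_G(U_n),\cO)$. They commute with Hecke operators and changes of level, and their product is $\Frob_\ell$. On the $\pi$-part, $\Phi_v$ is killed by the characteristic polynomial of $\rho_\pi(\Frob_v)$ \cite[Appendix]{Nek18}.
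\end{itemize}

\subsection{Connected components}\label{comp}
Fix $n\ge1$. Let $K_n\subseteq\SL_2(\cO_p)$ be the group of matrices that are upper unipotent modulo $p^n$, and let $B$ be its subgroup of upper triangular matrices. Let $K(p^m)$ be the principal congruence subgroup.

Each component of $Y_G(U_n)$ is $\Gamma_0\backslash\mathcal H^g$, where $\Gamma_0=G(\Q)^+\cap hU_nh^{-1}$ and $h=\diag(t,1)$ with $t_p=1$. Put
$$\Gamma=\SL_2(F)\cap F^\times\Gamma_0\cap K_n .$$
This group embeds in $\Gamma_0$ modulo its centre. Its index is a power of $2$: its image is cut out by asking that the determinant be a square, and then by a sign at each $\p\mid p$.

For $K\subseteq K_n$ open, let $Y_K$ be the variety $(\Gamma\cap K)\backslash\mathcal H^g$, viewed as an adic space over $C$. Let $j:Y_K\to X_K$ be its minimal compactification. Then $Y_{BK(p^m)}$ is an \'etale cover of a component of $Y_G(U_{n,m})$, of degree prime to $p$. For a suitable $N\ge3$ prime to $p$, the group $\Gamma$ has the normal subgroup $\Gamma(N)\cap K_n$. Replacing $\Gamma$ by it gives the \emph{neat tower}, a Galois cover with a fixed finite group.

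Each $Y_K$ carries an abelian scheme $A$ with real multiplication and a polarization of degree prime to $p$. We put $\omega=\omega_{A^\vee}$ and $\cJ=j_!(\cO^+/p)$. By \cite[Theorem 3.13]{Sch13}, there is an almost isomorphism
\begin{equation}\label{prim}
H^i_c(Y_K,\F_p)\otimes\cO_C/p\longrightarrow H^i_{\textrm{\'et}}(X_K,\cJ).
\end{equation}

\subsection{The Hodge--Tate period map}
On the open part of $X=\varprojlim X_K$ we have a trivialization $\eta:\cO_p^2\to T_pA$. The kernel of the Hodge--Tate map $\alpha:T_pA\otimes\cO\to\omega$ gives a line $\ell_\tau$ for each $\tau:F\to C$, and so a map $\pi:X\to(\mathbb P^1)^g$. Let $\sF$ be the Berkovich space of $(\mathbb P^1)^g$, and let $Z=\mathbb P^1(F\otimes\Q_p)\subseteq\sF$. For $y\in\sF$ put
$$J(y)=\{\tau:\ell_\tau\neq\langle e_1\rangle\},$$
and let $y_\infty$ be the point with $J(y_\infty)=\emptyset$. For the neat tower we have the following facts; see \cite[\S\S3.3, 4.1, 4.2]{Sch15}, \cite[\S5]{HJ23} and \cite[\S4.4]{BP21}.

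\begin{itemize}
\item[(P1)] The space $X$ is perfectoid, $\pi$ is equivariant, and $\det\omega=\pi^*\cO(1,\dots,1)$. Each point of $\sF$ has a basis of affinoid neighbourhoods $\cV$ that are \emph{good}: $\pi^{-1}\cV$ is affinoid perfectoid, comes from an affinoid at finite level, and has almost no higher cohomology with coefficients in $\cJ$. Rational subsets of good sets are good.
\item[(P2)] A rank one point lies above $Z$ if and only if it is a cusp or has bad or ordinary reduction.
\item[(P3)] At a geometric rank one point $x$ of good reduction, the pair $(A[p^\infty],\eta)$ over the valuation ring depends only on $\pi(x)$ \cite[Theorem B]{SW13}.
\end{itemize}

For either tower, put $X_B=\varprojlim_mX_{BK(p^m)}$. Then $\pi$ induces a map $\pi_B:X_{B,\textrm{\'et}}\to\sF/B$.

\section{Cohomology at Borel level}

In this section, we bound the stalks of $R\pi_{B*}\cJ$. The bound will let us extend cohomology classes from the fibre above $y_\infty$ to all of $X_B$.

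\subsection{Functions on $p$-divisible groups}

\begin{lem}\label{pdiv}
Let $C'/C$ be complete and algebraically closed, and let $\cG$ be a $p$-divisible group over $V=\cO_{C'}$. Let $Q_1,\dots,Q_s\in T_p\cG$ have linearly independent images under the Hodge--Tate map. For every $l\ge1$ and rational $\varepsilon>0$, there are $l'\ge l$ and $a\in\cO(\cG[p^{l'}])/p$ such that $a$ is invariant under translation by each $p^lQ_i$, and
$$\sum_{0\le k_i<p^l}a\big(x+\textstyle\sum_ik_iQ_i\big)=p^\varepsilon .$$
\end{lem}

\begin{proof}
Let $\mathcal D$ be the formal group of $\cG^\vee$. The image of the Hodge--Tate map spans its cotangent space over $C'$. We may therefore enlarge the set of $Q_i$ and assume $s=\dim\mathcal D$; summing over the extra translations recovers the original statement.

Each $Q_i$ is a character $f_i:\mathcal D\to\widehat{\mathbb G}_m$, and its Hodge--Tate image is $df_i$. Under Cartier duality, translation by $Q_i$ is the transpose of multiplication by $f_i$, and the function $1$ is evaluation at the origin. So it suffices to find a linear form $a:\cO(\mathcal D)\to V/p$, killing a power of the augmentation ideal, such that for all $\theta$ and $i$
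\begin{equation}\label{form}
a\big((f_i-1)^{p^l}\theta\big)=0,\qquad a\Big(\prod_i(f_i-1)^{p^l-1}\theta\Big)=p^\varepsilon\theta(0).
\end{equation}

Choose $\varpi$ with $\varpi^{s(p^l-1)}=p^\varepsilon$. Let $\mathbb D$ be the closed polydisc of radius $|\varpi|$ in the generic fibre of $\widehat{\mathbb G}_m^s$. The homomorphism $f=(f_i)$ restricts to an isomorphism $E_0\to\mathbb D_0$ of small open affinoid subgroups. Hence $[p^r]^{-1}E_0\to[p^r]^{-1}\mathbb D_0$ is finite \'etale for every $r$. For large $r$ its target contains $\mathbb D$, and the preimage of $\mathbb D$ is an affinoid group $E$ that is finite \'etale over $\mathbb D$.

By the Grauert--Remmert theorem, $\cO^+(E)$ is finite over $\cO^+(\mathbb D)=V\langle u_1,\dots,u_s\rangle$, where $u_i=(f_i-1)/\varpi$. Its special fibre is a reduced algebraic group of dimension $s$. It is therefore smooth, and so flat over the affine space on which it is finite. Thus $\cO^+(E)$ is projective over $V\langle u\rangle$, and evaluation at the origin lifts to a $V\langle u\rangle$-linear map $\mu:\cO^+(E)\to V\langle u\rangle$.

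Let $a(\theta)$ be the coefficient of $\prod_iu_i^{p^l-1}$ in $\mu(\theta)$, modulo $p$. Then \eqref{form} holds. The coordinates of $\mathcal D$ are topologically nilpotent on $E$, so $a$ kills a power of the augmentation ideal.
\end{proof}

\subsection{A criterion for the vanishing of homology}
Since $p$ is odd, $B$ is a torsion-free pro-$p$ Lie group of dimension $2g$. Thus $H^i(B,-)\cong H_{2g-i}(B,-)$ on smooth $\F_p$-representations. For $m\geq n$ put $B_m=B\cap K(p^m)$. Let $\mathfrak b\cong\Z_p^{2g}$ be the additive group of upper triangular matrices of trace zero over $\cO_p$. For $l\le m$, the map $1+p^m\xi\mapsto\xi$ identifies $B_m/B_{m+l}$ with $\mathfrak b/p^l$. In this way $\mathfrak b$ acts on $B_{m+l}$-invariants.

\begin{lem}\label{hom}
Let $\mathfrak z\subseteq\mathfrak b$ be a direct summand of rank $s$. Let $\cA$ be an $\cO_C/p$-algebra with a smooth action of $B_{m_0}$. Fix $c\in\cO_C$ and integers $0=l_0<l_1<\dots<l_{s^2}$. Suppose that for all large $m$ and all $r<s^2$ there is $a_r\in\cA^{B_{m+l_{r+1}}}$, fixed by $p^{l_r+1}\mathfrak z$, whose trace under $\mathfrak z/p^{l_r+1}$ is $c$. Then $c^{s^2}$ kills $H_i(B_{m_0},M)$ for $i<s$, for every $\cA$-module $M$ with a smooth semilinear action.
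\end{lem}

\begin{proof}
Take $m$ large and put $\cA_r=\cA^{B_{m+l_r}}$. On $\mathfrak z$-cohomology, the map $c:\cA_r\to\cA_{r+1}$ is the composite of restriction to $p^{l_r+1}\mathfrak z$, multiplication by $a_r$, and corestriction. The restriction is zero in positive degrees, because $p^{l_r}\mathfrak z$ acts trivially on $\cA_r$ and $p\cA_r=0$. In total degree greater than $2g-s$, the spectral sequence $H^a(\mathfrak b/\mathfrak z,H^b(\mathfrak z,-))$ only involves $1\le b\le s$. Hence
\begin{equation}\label{zero}
c^s:H_i(\mathfrak b,\cA_r)\to H_i(\mathfrak b,\cA_{r+s})\quad\text{is zero for }i<s.
\end{equation}

We may replace $\mathfrak b$ by $B_m$ in \eqref{zero}. Indeed, let $\mathfrak n$ be the maximal ideal of $\F_p[[B_m]]$. The associated graded ring is polynomial, and the standard generators commute modulo $\mathfrak n^{p^m}$. Lifting the graded Koszul complex one differential at a time gives a free resolution of $\F_p$ whose differentials agree with the Koszul differentials modulo $\mathfrak n^{p^m-1}$. This ideal kills every $\cA_r$ once $m$ is large, since the $l_r$ do not depend on $m$.

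A class in $H_i(B_{m_0},M)$ comes from a finite subrepresentation $M_0$. Take $m$ so large that $B_m$ acts trivially on $M_0$. Apply \eqref{zero} $s$ times in the spectral sequence
$$H_a\big(B_{m_0}/B_m,\,M_0\otimes H_b(B_m,\cA_r)\big)\Longrightarrow H_{a+b}(B_{m_0},M_0\otimes\cA_r).$$
We find that $c^{s^2}:M_0\otimes\cA_0\to M_0\otimes\cA_{s^2}$ is zero on $H_i$ for $i<s$. The map $c^{s^2}:M_0\to M$ factors through this one.
\end{proof}

\subsection{The stalks}

\begin{prop}\label{stalk}
Let $y\in\sF$. The stalk of $R^b\pi_{B*}\cJ$ at the orbit $By$ is almost zero for $b>g$. If $y\notin Z$, it is almost zero for $b>g-|J(y)|$.
\end{prop}

\begin{proof}
A free resolution of $\F_p$ over the group of the neat cover gives a left resolution of $\cJ$ by sums of pushforwards of $\cJ$ from that cover. The functor $R\pi_{B*}$ has cohomological dimension at most $2g$ on torsion sheaves. So we may work with the neat tower.

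\emph{Step 1: rational points.} Let $y\in Z$. The $B$-translates of a small polydisc around $y$ are equal or disjoint. By (P1), the stalk is then a filtered colimit of groups $H^b(W,\cJ)$, where $W$ is an affinoid of dimension $g$. Such a $W$ is finite over a polydisc, which we embed in a torus. Its pullback to the perfectoid torus is a $\Z_p^g$-cover, and is affinoid perfectoid by \cite[Theorem 10.11]{BS22}. So $H^b(W,\cO^+/p)$ is almost zero for $b>g$. The same holds for $\cJ$, since the boundary is finite.

\emph{Step 2: an affine model.} From now on $y\notin Z$. By (P2) and (P3), the rank one points above $y$ specialize into one non-ordinary Ekedahl--Oort stratum of the integral model of level $\Gamma(N)$; we pull the stratification back from the Siegel variety. The corresponding closed stratum avoids the cusps. It carries a section of a power of $\det\omega$ whose non-vanishing locus is the stratum \cite{Box15,GK19}.

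Since $\det\omega$ is ample on the minimal compactification, a power of this section extends to a global section that vanishes at the cusps. Its non-vanishing locus is an affine formal scheme $\mathfrak W$, over which $\cG=A[p^\infty]^2$ is a $p$-divisible group. Let $W\subseteq X$ be the preimage of its generic fibre. It is stable under $B$ and contains all rank one points above $By$. For small good $\cV$, the set $W\cap\pi^{-1}\cV$ is rational in $\pi^{-1}\cV$. Write $R^+_\cV=\cO^+(W\cap\pi^{-1}\cV)$.

For $\xi\in M_2(\cO_p)$ put $P(\xi)=\eta\circ\xi\in T_p\cG$, and let $P(\xi)_l$ be its image in $\cG[p^l]$. At $y$, the kernel of $\alpha\circ P$ on the $\tau$-part of $\mathfrak b$ consists of the matrices with image in $\ell_\tau$. Having trace zero, these are nilpotent. So this kernel is a line if $\ell_\tau=\langle e_1\rangle$, and is zero otherwise. Thus $\alpha\circ P$ has rank $s=g+|J(y)|$ on $\mathfrak b$. Choose members $\xi_1,\dots,\xi_s$ of a basis of $\mathfrak b$ with independent images. Let $\mathfrak z$ be their span, and put $Q_i=P(\xi_i)$.

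\emph{Step 3: spreading out.} Fix $\varepsilon$ and $l$, and let $l'$ be given by Lemma \ref{pdiv} at one point above $y$. We claim that, for $\cV$ small, the conclusion of that lemma holds over $R^+_\cV$ with $p^{2\varepsilon}$ in place of $p^\varepsilon$.

The conditions on $a$ are linear. They are solvable exactly when a certain element of a finitely presented $\cO^+(W)/p$-module vanishes. Present this module over $\cO^+(W)$ by a matrix $\Theta$, and lift the element to a vector $w$. Let $d_1,\dots,d_t$ be the maximal minors of $\Theta$, and let $d'_j$ be those of $(\Theta\,|\,w)$. By (P3) and Lemma \ref{pdiv}, the functions $\max|d_i|$ and $\max|d'_j|$ equal the same nonzero constant at all rank one points above $y$.

Let $\delta>0$ be rational. By compactness there are $z\in C^\times$ and $\cV$ such that, on $W\cap\pi^{-1}\cV$,
$$|p^\delta z|\le\max|d_i|\le\max|d'_j|\le|z|.$$
The Koszul complex of the $d_i/z$ over $\cO^+$ has almost acyclic terms, and its homology sheaves are killed by $p^\delta$. Therefore $p^{(t+2)\delta}=\sum c_id_i/z$ with $c_i\in R^+_\cV$. By Cramer's rule, $d_iw=\Theta x_i$, where $x_i/z$ has entries in $R^+_\cV$. So $p^{(t+2)\delta}w$ lies in the image of $\Theta$. Taking $(t+2)\delta=\varepsilon$ proves the claim.

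Starting from $l_0=0$, apply the claim with $l=l_r+1$ to obtain $l_{r+1}=l'$ and a function $a^{(r)}$, for each $r<s^2$. Choose one $\cV$ that works for all $r$, and put $\cA=R^+_\cV/p$. Choose $m_0$ such that $B_{m_0}$ stabilizes $\cV$ and fixes the coefficients of all the $a^{(r)}$.

\emph{Step 4: conclusion.} Let $m$ be large and write $l'=l_{r+1}$. Let $S$ be the ring of power-bounded functions on the affinoid of level $K(p^m)$ above $\mathfrak W$. The scheme
$$\mathcal P=\{x\in\cG[p^{m+l'}]:p^{l'}x=P(1)_m\}$$
is a $\cG[p^{l'}]$-torsor over $S$. As it is finite and faithfully flat, there is an $S$-linear map $\mu:\cO(\mathcal P)\to S$ with $\mu(1)=1$. Put
$$a_r=\mu\big(x\mapsto a^{(r)}(P(1)_{m+l'}-x)\big)\in\cA .$$
An element $1+p^m\xi\in B_m$ fixes $\mu$ and $a^{(r)}$, and translates $P(1)_{m+l'}$ by $P(\xi)_{l'}$. So the $a_r$ satisfy the hypothesis of Lemma \ref{hom}, with $c=p^{2\varepsilon}$.

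Let $\mathcal M=\pi_*(\m_C\otimes\cJ)$, a sheaf on $\sF$. By (P1) and Hochschild--Serre, the stalk in question is almost $H^b(B,\mathcal M(By))$. The sheaf $\m_C\otimes\cO^+/p$ has the same stalk at a point and at its rank one generization, so it comes from the Berkovich space of $X$. Hence $\mathcal M(B_{m_0}y)$ is its space of sections over a compact set of rank one points of $W\cap\pi^{-1}\cV$. In particular it is an $\cA$-module.

Now $\mathcal M(By)$ is a finite sum of $B$-conjugates of this module. By Lemma \ref{hom} and Hochschild--Serre for $B_{m_0}\subseteq B$, the group $H_i(B,\mathcal M(By))$ is killed by $p^{2s^3\varepsilon}$ for $i<s$. Since $\varepsilon$ is arbitrary and $2g-s=g-|J(y)|$, we are done.
\end{proof}

\begin{thm}\label{extend}
The group $H^i(X_B,\cJ)$ is almost zero for $i>g$. The map from $H^g(X_B,\cJ)$ to the stalk of $R^g\pi_{B*}\cJ$ at $y_\infty$ is almost surjective.
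\end{thm}

\begin{proof}
The closed set $\sF_b=\{y:|J(y)|\le g-b\}$ is a subvariety of dimension $g-b$. The quotient of its adic space by $B$ is spectral of Krull dimension at most $g-b$, as in \cite{CGH20}. It thus has cohomological dimension at most $g-b$ \cite{Sche92}. It maps onto its Hausdorff quotient $\sF_b/B$, and each fibre has a generic point. So pullback along this map preserves cohomology, and the same bound holds for $\sF_b/B$.

Let $u$ be the inclusion of the complement of $Z/B$. By Proposition \ref{stalk}, $u_!u^*R^b\pi_{B*}\cJ$ is almost supported on $\sF_b/B$. Hence $u_!u^*R\pi_{B*}\cJ$ has almost no cohomology in degrees above $g$. Since $Z/B$ is profinite, the map
$$H^i(X_B,\cJ)\to H^0(Z/B,R^i\pi_{B*}\cJ)$$
is therefore almost surjective for $i=g$ and almost bijective for $i>g$. Its target surjects onto each stalk, and is almost zero for $i>g$.
\end{proof}

\begin{cor}\label{control}
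Assume \textup{(H1)}. Then $\bH$ is finite free over $\Lambda_n$ for $n\ge1$. For all $n\ge0$, all weights $\lambda$ and $R\in\{\cO,k\}$, we have
$$\bH\otimes_{\Lambda_n}R[-\lambda]\cong e'H^g(Y_G(U_n),V_\lambda\otimes R)_\m .$$
\end{cor}

\begin{proof}
By Theorem \ref{extend} and \eqref{prim}, $\varinjlim_mH^i_c(Y_{BK(p^m)},\F_p)=0$ for $i>g$. The covers in \S\ref{comp} have degree prime to $p$, so $eH^i_c(Y_G(U_n),\F_p)=0$ for $i>g$ and $n\geq1$. Hence $e'H^i_c=0$ for $i>g$, and by duality $e'H^i=0$ for $i<g$.

Localize at the spherical ideal below $\m$. Then $e'H^i(Y_G(U_n),\F_p)$ is concentrated in degree $g$. So is the cohomology with $\cO$-coefficients, and it is torsion-free. Take $n=1$, $\lambda=0$ and $R=k$ in \eqref{tor}. This shows that $\Tor_1$ vanishes, so $e'H^g(Y_G(U_m),\cO)_\m$ is free over the local ring $\cO[\fS_1/\fS_m]$. The term $\Tor_0$ gives the stated isomorphisms at finite level, and we pass to the limit over $m$.
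\end{proof}

\section{Construction of an integral Eichler--Shimura map}

In this section, we take $n=1$ and compute the image of ordinary cohomology in the space of cusp forms. Let $Y=Y_{K_1}$. Let $S(Y)$ be the space of weight two cusp forms over $C$, viewed as the $g$-forms on a smooth compactification. The isomorphism $R^g\nu_*\widehat\cO\cong\Omega^g(-g)$ of \cite[Proposition 3.23]{Sch13} gives the Hodge--Tate map
$$\HT:H^g_c(Y,\Z_p)\otimes\cO_C\to S(Y)(-g).$$
It commutes with Galois actions, and with pullback and trace along finite \'etale maps. We drop the twist until Section \ref{final}. The matrix $\diag(p,1)$ normalizes the tame level of $\Gamma$. So $\mathcal U_p$ is defined on each $Y_{BK(p^m)}$, compatibly with $Y_G(U_{1,m})$, and a power of it lowers the level to $K_1$.

\subsection{Expansions at the cusp}
A form $f\in S(Y)$ has an expansion $\sum a_\beta q^\beta\,\frac{dq}q$ at the cusp $\infty$. Here $\frac{dq}q$ is the wedge of the $d\log q^{\beta_i}$ over a basis of the lattice of exponents. Let $S(Y)^\circ$ be the lattice of forms with all $a_\beta\in\cO_C$. The operator $\mathcal U_p$ replaces $a_\beta$ by $a_{p\beta}$.

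For totally positive $r\in F$, let $T_r$ be the affinoid torus $|q^\beta|=|p|^{\mathrm{Tr}(r\beta)}$. The Tate uniformization at the cusp maps $T_r$ to the fibre of $X_B$ above $y_\infty$. Over $T_r$, the $B$-torsor $X\to X_B$ reduces to the unipotent subgroup, and there it is the Kummer cover that extracts $p$-power roots of the $q^\beta$.

Computing with this cover, $H^g(T_r,\widehat\cO^+)$ is almost the sum of $\cO^+(T_r)$ and a torsion module. The map $\HT$ is the projection to $\cO^+(T_r)\frac{dq}q$, since it sends Kummer classes to logarithmic differentials \cite[Lemma 3.24]{Sch13}. There is almost no cohomology above degree $g$, so we can reduce this map modulo $p$. We obtain almost maps
$$\HT_r:H^g(X_B,\cJ)\to H^g(T_r,\cO^+/p)\to\cO^+(T_r)/p$$
that factor through the stalk at $y_\infty$. On these tori $\mathcal U_p$ is the trace along $q\mapsto q^p$, so $\HT_{pr}\circ\,\mathcal U_p=\mathcal U_p\circ\HT_r$.

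\begin{prop}\label{surj}
We have $\HT(eH^g_c(Y,\Z_p)\otimes\cO_C)=eS(Y)^\circ$.
\end{prop}

\begin{proof}
A form in the image is bounded by $1$ on every $T_r$. Letting $r\to0$ shows that it lies in $S(Y)^\circ$.

Conversely, let $f\in eS(Y)^\circ$ and let $\varepsilon>0$ be rational. Put $\sigma=\bigwedge_i\alpha(\eta(b_ie_2))$, where $(b_i)$ is a basis of $\cO_F$. This section trivializes $\det\omega$ above a neighbourhood of $y_\infty$. By the Kodaira--Spencer isomorphism, $f/\sigma^2$ is a function there, and it vanishes on the boundary. Let $\tilde f$ be its constant multiple that restricts to $\sum a_\beta q^\beta$ on the tori.

The fibre above $y_\infty$ lies over the ordinary locus (including the cusps) where $\eta(e_1)$ generates the multiplicative part. On this fibre $\sigma$ generates the integral structure of $\det\omega$. The Igusa cover is irreducible, so the $q$-expansion principle \cite[\S\S4--5]{DR80} gives $|\tilde f|\le1$ at its rank one points. By compactness, $|p^\varepsilon\tilde f|\le1$ above a neighbourhood of $y_\infty$.

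An element $\smat{t}{b}{0}{t^{-1}}\in B$ multiplies $\sigma$ by $\prod_\tau(\tau(t)^{-1}+\tau(b)w_\tau)$, where the coordinates $w_\tau$ vanish at $y_\infty$. Near $y_\infty$ this factor is $1$ modulo $p$. So $p^\varepsilon\tilde f$ defines a section of $\cJ$ on $X_B$ above a neighbourhood of $y_\infty$.

The homomorphism $B\to\cO_p/p$ given by $b$ defines $g$ classes in $H^1(B,\F_p)$. Their cup product $c$ restricts, for a suitable basis, to the top Kummer class on each $T_r$. By Theorem \ref{extend} and \eqref{prim}, the germ of $p^{2\varepsilon}\tilde f\cup c$ comes from a class
$$x\in H^g_c(Y_{BK(p^m)},\F_p)\otimes\cO_C/p$$
for some $m$. Thus $\HT_r(x)=p^{2\varepsilon}f$ for all $r$.

For large $i$, the class $\mathcal U_p^{i!}x$ is ordinary of level $K_1$, and $\mathcal U_p^{i!}f\equiv f$ modulo $p$. Theorem \ref{extend} also gives $eH^{g+1}_c(Y,\F_p)=0$, and hence $eH^{g+1}_c(Y,\Z_p)=0$. So $\mathcal U_p^{i!}x$ lifts to some $x'\in eH^g_c(Y,\Z_p)\otimes\cO_C$. The form $\HT(x')-p^{2\varepsilon}f$ is bounded by $|p|$ on every $T_r$, so it lies in $pS(Y)^\circ$.

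The cokernel of $\HT$ in $eS(Y)^\circ$ is thus a finitely presented $\cO_C$-module that is almost zero modulo $p$. It is therefore zero.
\end{proof}

\subsection{Duality with the Hecke algebra}
Assume (H1). Let $H_1$ be the summand of $eH^g_c(Y_G(U_1),\cO)$ that is Poincar\'e dual to $\bH\otimes_{\Lambda_1}\cO$. Let $h_1$ be the quotient of $\bh$ that acts faithfully on it, by transposition. This is a local factor of Hida's nearly ordinary Hecke algebra of weight two.

Let $S_1$ be the corresponding space of cusp forms over $C$. With Hida's adelic Fourier coefficients, the pairing $a(1,Tf)$ identifies $S_1$ with $\Hom_\cO(h_1,C)$ \cite[\S\S2--3]{Hid91}. By the Eichler--Shimura--Harder isomorphism,
\begin{equation}\label{rank}
\operatorname{rank}_\cO H_1=2^g\dim S_1=2^g\operatorname{rank}_\cO h_1 .
\end{equation}

\begin{cor}\label{ES}
The image of $\HT:H_1\otimes_\cO\cO_C\to S_1$ is isomorphic to $\Hom_\cO(h_1,\cO_C)$ as a module over $h_1\otimes_\cO\cO_C$.
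\end{cor}

\begin{proof}
Apply Proposition \ref{surj} to the cover of each component, and take the trace. The image then consists of the forms in $S_1$ with integral expansion at the cusp $\infty$ of every component. Up to $p$-adic units and one common constant, each coefficient of these expansions is $a(1,Tf)$ for some $T\in h_1$. For one coefficient, indexed by a unit idele, $T$ is invertible. The image is also stable under $h_1$. So, up to that constant, it is the set of $f$ with $a(1,Tf)\in\cO_C$ for all $T\in h_1$.
\end{proof}

\section{Construction of a tensor decomposition}

In this section, we assume (H1) and prove the following.

\begin{thm}\label{tensor}
There is an $\bh$-module $M$ such that $\bH\cong\As(\rho)\otimes_\bh M$ as $\bh[G_\Q]$-modules.
\end{thm}

By Morita equivalence, we must extend the action of $\bh[G_\Q]$ to an action of $\End_\bh(\As\rho)$. We call such an extension a \emph{tensor structure}. The finite module $\bH/\m^r$ has only finitely many tensor structures, and an inverse limit of finite non-empty sets is non-empty. So it suffices to fix $r\ge1$ and construct one on $\bH/p^r$.

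\subsection{Removing the CM forms}
Suppose that a form in the family has CM by a field $L$. Then $\overline\rho$ is induced from $L$, and ordinarity forces all primes above $p$ to split in $L$. Only finitely many CM extensions $L$ have these two properties, and by (H1) none lies in $F(\zeta_{p^\infty})$. For each of them choose a new prime $v\nmid\mathfrak Np$, inert in $L$, with $N(v)\equiv1\bmod p^r$. Let $\Sigma$ be the set of these primes. For $v\in\Sigma$, the matrix $\overline\rho(\Frob_v)$ has trace zero, so its eigenvalues are distinct.

Let $\Delta_v$ be the quotient of $(\cO_F/v)^\times$ of order $p^r$, and put $\Delta=\prod\Delta_v$. Shrink the level at each $v\in\Sigma$ to the matrices $\smat abcd$ with $c\equiv0\bmod v$ and $a/d$ trivial in $\Delta_v$. Let $\bH_\Sigma$ be the resulting module, localized at $\m$ and at one eigenvalue of each $\mathcal U'_v$. The proof of Corollary \ref{control} applies with the extra covering group $\Delta$. It shows that $\bH_\Sigma$ is free over $\Lambda_1[\Delta]$, and that its $\Delta$-coinvariants are the module of Iwahori level at $\Sigma$. The latter is isomorphic to $\bH$, by the usual lemma on Taylor--Wiles primes (see \cite[\S2]{Tay06}).

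Let $\bH'$ be the quotient of $\bH_\Sigma$ by the elements $\sum_{\delta\in\Delta_v}\delta$, for $v\in\Sigma$. It is free over $\Lambda_1$, and $\bH/p^r$ is its quotient by an ideal of $\cO[\Delta]$.

No form $\pi$ occurring in $\bH'$ has CM. Indeed, for $v\in\Sigma$ the group $\Delta_v$ acts on it by a character $\chi\ne1$. So $\pi_v$ is a principal series whose two characters restrict to $\chi$ and $\chi^{-1}$ on the units. As $\chi^2\ne1$, it is not isomorphic to its unramified quadratic twist.

Let $\T'$ be the algebra generated on $\bH'$ by $\Lambda_0[\Delta]$ and the operators away from $\mathfrak N$ and $\Sigma$. It is reduced, and carries a representation that we again call $\rho$. Fix $n\geq1$ such that $\fS_n$ is torsion-free. Then $\Lambda_n$ is a regular local ring, over which $\T'$ is finite and torsion-free. Let $\widetilde F$ be the Galois closure of $F$. We have
$$\As(\rho)|_{G_{\widetilde F}}=\bigotimes_\tau\rho_\tau,$$
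where the $\rho_\tau$ are the conjugates of $\rho$.

\subsection{The reducible locus}

\begin{lem}\label{codim}
Let $\mathfrak q$ be a prime of $\T'$ at which $\rho|_{G_{\widetilde F}}$ is not absolutely irreducible. Then $\mathfrak q\cap\Lambda_n$ has height at least two.
\end{lem}

\begin{proof}
By (H1) we have $\widetilde F\ne F$, so $g\ge3$. It suffices to show that $\kappa\bmod\mathfrak q$ is trivial on a subgroup of $\cO_p^\times$ of $\Z_p$-rank two. For then (G1) shows that $\mathfrak q$ contains the kernel of a character of a subring $\cO[[\Z_p^2]]$, over which $\Lambda_n$ is flat.

If $\rho\bmod\mathfrak q$ has finite projective image, then $\kappa$ has finite order and we are done. Otherwise, by Clifford theory, it is induced from a character $\chi$ of a quadratic extension $L\subseteq\widetilde F$ of $F$. This field $L$ is totally real. At a prime $\p$ that is not split in $L$, the ratio $\psi_\p/\psi'_\p$ is quadratic. At a split prime it is the restriction of $\chi/\chi^c$ to one prime $\mathfrak P$ above $\p$.

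Let $d$ be the total degree of the split primes. The kernel of $\kappa$ meets the factor of $\cO_p^\times$ at the non-split primes in a subgroup of rank $g-d$. The units of $L$ of relative norm one have rank $g$. By global reciprocity for $\chi/\chi^c$, the kernel of $\kappa$ also contains the image in $\prod_{\mathfrak P}\cO_{\mathfrak P}^\times$ of a finite index subgroup of these units. It remains to see that the closure of this image has rank at least $\min(d,2)$.

This is clear if $d\le1$. If $d\ge2$, take two $p$-adic embeddings $\tau_1,\tau_2$ of $L$ that induce chosen primes $\mathfrak P$; they differ on $F$. Let $u_1,\dots,u_g$ be independent units of relative norm one. The columns of the matrix $(\log_p\tau_i(u_j))$ are linearly independent over $\Q$. So are its rows, by Dirichlet's theorem. As $g\ge3$, the $p$-adic six exponentials theorem \cite{Ser66} shows that this matrix has rank two.
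\end{proof}

\subsection{Proof of Theorem \ref{tensor}}
Choose a self-dual weight $\lambda$ whose entries $k_\tau$ are pairwise distinct. Each minimal prime of $\T'$ lies over the zero ideal of $\Lambda_n$. By going up and Corollary \ref{control}, it specializes to an eigenform $\pi$ of weight $\lambda$, which does not have CM.

For such $\pi$, each $\rho_{\pi,\tau}$ has Zariski dense image in $\PGL_2$. The adjoints of the $\rho_{\pi,\tau}$ have different Hodge--Tate weights at a fixed embedding of $\widetilde F$, so they are pairwise non-isomorphic. By Goursat's lemma, $G_{\widetilde F}$ has Zariski dense image in $\PGL_2^g$. We draw two conclusions, valid at all minimal primes of $\T'$ at once:
\begin{itemize}
\item[(i)] $\As(\rho)$ is absolutely irreducible;
\item[(ii)] for $\sigma$ in a dense open subset of $G_{\widetilde F}$, the $2^g$ eigenvalues of $\As(\rho)(\sigma)$ are distinct.
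\end{itemize}

Put $\mathcal E=\End_{\T'}(\As\rho)=\bigotimes_\tau\mathcal E_\tau$, where $\mathcal E_\tau=\End_{\T'}(\rho_\tau)$. Let $\mathcal K$ be the fraction field of $\Lambda_n$. The module $\bH'$ embeds in the product of its weight two eigenspaces. So by (G2), the kernel of $\T'[G_\Q]\to\mathcal E$ kills $\bH'$. By (i), this map is surjective after tensoring with $\mathcal K$. Hence $\mathcal E$ acts on $\bH'\otimes\mathcal K$, and commutes with all Hecke operators. We show that it preserves $\bH'$.

Let $\sigma$ as in (ii) be a Frobenius element above a prime $\ell$ as in (G3). Then $\rho_\tau(\sigma)$ is a Frobenius at a prime $v(\tau)\mid\ell$, and $\tau\mapsto v(\tau)$ is a bijection. Extend scalars to an algebraic closure of the residue field at a minimal prime. By (G3) and (ii), the $\Phi_{v(\tau)}$ are simultaneously diagonalizable, and the eigenvalues of $\Phi_{v(\tau)}$ are eigenvalues of $\rho_\tau(\sigma)$. Their product is $\sigma$. By (ii), an eigenvalue of $\sigma$ is a product of eigenvalues of the $\rho_\tau(\sigma)$ in only one way. Therefore $\Phi_{v(\tau)}$ acts as $\rho_\tau(\sigma)\in\mathcal E_\tau$.

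The operators $\Phi_v$ preserve $\bH'$. By the Chebotarev density theorem, $\bH'$ is therefore stable under the $\T'$-span $\mathcal R_\tau$ of $\rho_\tau(G_{\widetilde F})$. By Burnside's theorem and Lemma \ref{codim}, $\mathcal R_\tau$ and $\mathcal E_\tau$ agree at every height one prime of $\Lambda_n$. Since $\bH'$ is free, it is the intersection of its localizations at these primes. So it is stable under every $\mathcal E_\tau$, and hence under $\mathcal E$.

This action descends to $\bH/p^r$. There it commutes with $\bh$, because by Chebotarev the operators at $\Sigma$ are not needed to generate $\bh$. We have thus constructed a tensor structure on $\bH/p^r$. \qed

\section{Proof of the control theorem}\label{final}

In this section, we combine Corollary \ref{ES} with Theorem \ref{tensor}.

\begin{proof}[Proof of Theorem \ref{main}]
The assertions under (H1) alone are Corollary \ref{control} and Theorem \ref{tensor}. Now assume (H2) as well.

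(a) Put $M_1=M\otimes_{\Lambda_1}\cO$ and $\rho^*=\rho^\vee(-1)$. Then
$$H_1\cong\As(\rho^*)\otimes_\bh M_1^\vee,\qquad M_1^\vee=\Hom_\cO(M_1,\cO).$$
By \eqref{rank}, the free $\cO$-modules $M_1$ and $h_1$ have the same rank.

Let $\T_1$ be the image of $\T$ in $h_1$; it is reduced. View $\rho^*$ as a free $\T_1$-module of rank two. For $\p\mid p$, let $L_\p$ be its largest quotient on which $G_{F_\p}$ acts by $\psi_\p^{-1}\chi_{\rm cyc}^{-1}$. By (H2), $L_\p/\m$ has dimension at most one, so $L_\p$ is cyclic. By (G1) it is nonzero at every minimal prime. Hence it is free of rank one.

An open subgroup $I$ of the inertia group of $\Q_p$ preserves each tensor factor of $\As(\rho^*)$. Taking the quotient $L_\p$ in each factor gives an $h_1$-linear surjection $H_1\to M_1^\vee$. After shrinking $I$, the kernel has a filtration on whose graded pieces $I$ acts by $\chi_{\rm cyc}^{-i}$ with $i<g$. By Tate's theorem, such a module has no nonzero $I$-equivariant map to $C(-g)$. So $\HT$ factors through $M_1^\vee$, and Corollary \ref{ES} gives a surjection
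$$M_1^\vee\otimes_\cO\cO_C\longrightarrow\Hom_\cO(h_1,\cO_C).$$
Both sides are free of the same rank over $\cO_C$, so this is an isomorphism. Dualizing gives $M_1\otimes\cO_C\cong h_1\otimes\cO_C$. Thus $M/\m M$ has dimension one, and $M$ is cyclic by Nakayama's lemma. It is faithful because $\bH$ is. Hence $M\cong\bh$.

(b) By (a), $\bh$ is a direct summand of $\bH$, so it is free over the local ring $\Lambda_n$. Moreover $h_1=\bh\otimes_{\Lambda_1}\cO$. The Poincar\'e pairing, twisted by the Atkin--Lehner involution at $\mathfrak Np$, identifies $H_1$ with its $\cO$-dual as an $h_1$-module. That dual is free, so $h_1$ is Gorenstein. Finally, $\Lambda_1$ is a complete intersection and $\Lambda_1\to\bh$ is flat with Gorenstein closed fibre. So $\bh$ is Gorenstein.

(c) This follows from (a) and Corollary \ref{control}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{multone}]
By Corollary \ref{control} and Theorem \ref{main}(a), the localized cohomology is $\As(\rho)\otimes_{\Lambda_n}k$. By Theorem \ref{main}(b), the Artinian ring $\bh\otimes_{\Lambda_n}k$ is Gorenstein, so its socle has dimension one.
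\end{proof}

\begin{proof}[Proof of Corollary \ref{odd}]
Hypothesis (H1) holds because $p$ is unramified. Since $D=\cO_p^\times$, the character $\det\overline\rho$ is inverse cyclotomic on inertia at $\p$. It therefore takes the value $(-1)^{[F_\p:\Q_p]}=-1$ at $-1\in F_\p^\times$. So it is not the square of a character of $F_\p^\times$, and (H2) holds.
\end{proof}

\end{document}
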